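\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BG}{{\mathbb{G}}}
\newcommand{\BL}{{\mathbb{L}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\Fg}{{\mathfrak g}}
\newcommand{\Fh}{{\mathfrak h}}
\newcommand{\Fp}{{\mathfrak p}}
\newcommand{\Fq}{{\mathfrak q}}
\newcommand{\Fs}{{\mathfrak s}}
\newcommand{\Fu}{{\mathfrak u}}
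\newcommand{\bK}{{\mathbf K}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ob}{\mathrm{ob}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Reduced Donaldson--Thomas cohomology]{Reduced Donaldson--Thomas cohomology and noncommutative abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a polarized abelian threefold. We consider stable objects on $A$, of arbitrary rank, whose Chern character is a polynomial in the polarization, has positive discriminant, and satisfies a coprimality condition. We prove that on a very general noncommutative deformation of $A$ all such objects are rigid modulo $A \times \widehat{A}$, and we count them. We deduce that on $A$ itself the cohomology of the Donaldson--Thomas perverse sheaf, twisted by a general rank one local system, is concentrated in degree $0$. This proves, for these classes, a mathematical form of the zero angular momentum conjecture of Sen and Chowdhury--Garavuso--Mondal--Sen.
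\end{abstract}
\baselineskip=14.5pt
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Positivity}
Let $A$ be an abelian threefold and let $\beta \in H_2(A,\BZ)$ be a curve class of type $(d_1,d_2,d_3)$. The reduced Donaldson--Thomas (DT) invariant $\DT^{\mathrm{red}}_{n,\beta}$ is the Euler characteristic of $\Hilb^n(A,\beta)/A$ weighted by the Behrend function \cite{Gul, OS1}. Define integers $\NN(\Delta)$ by
\begin{equation} \label{defN}
\sum_{\Delta} \NN(\Delta) q^{\Delta}
= \frac{\sum_{j \in \BZ} q^{j^2-1}}{\prod_{m \geq 1} (1-q^{4m})^6}
= q^{-1} + 2 + 8q^3 + 12 q^4 + 39 q^7 + 56 q^8 + \ldots
\end{equation}
When there are no multiple cover terms, the conjecture of \cite{BOPY} reads
\[ \DT^{\mathrm{red}}_{n,\beta} = \NN(4d_1d_2d_3 - n^2). \]
The right hand side is never negative. This is not visible from the definition, since the Hilbert schemes are singular and have components of large dimension.

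Physics offers an explanation. For $\Delta > 0$ the number $\NN(\Delta)$ is the index of a black hole in $\mathcal{N}=8$ string theory \cite{MMS}. Sen \cite{Sen} argued that all microstates of such a black hole have zero angular momentum, which geometrically means cohomological degree zero. Chowdhury, Garavuso, Mondal and Sen \cite{CGMS} conjectured more precisely that for a generic metric and $B$-field the moduli space of D-branes is a finite set, once the translations are divided out. They checked this by computer in a quiver model for $\Delta = 4, 8, 12$. See \cite{CM} for recent calculations.

We prove both predictions, formulated in the derived category, for a set of classes which realizes every positive discriminant.

\subsection{Admissible classes}
Let $G = A \times \widehat{A}$. The lattice
\[ V = H_1(G,\BZ) = H_1(A,\BZ) \oplus H^1(A,\BZ) \]
acts on $H^{\ast}(A,\BZ)$ by contraction and cup product. Let $H$ be an ample class. The discriminant of $v = r + aH + bH^2/2 + cH^3/6$ is
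\[ \Delta(v) = (H^3/6)^2 \big( 4(a^2-rb)(b^2-ac) - (rc-ab)^2 \big). \]

\begin{defn}
A class $v \in H^{\mathrm{ev}}(A,\BZ)$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $v \in \BQ[H]$ for some ample class $H$,
\item[(ii)] $\Delta(v) > 0$,
\item[(iii)] the map $V \to H^{\mathrm{odd}}(A,\BZ)$, $x \mapsto x \cdot v$, is injective modulo every prime.
\end{enumerate}
\end{defn}

Condition (i) holds for all Chern characters if $A$ has Picard rank one. Condition (iii) excludes multiple covers. If $\beta$ is a curve class of type $(d_1,d_2,d_3)$ with $d_1 | d_2 | d_3$, then $(1,0,-\beta,-n)$ is admissible if and only if
\begin{equation} \label{curvecond}
n^2 < 4d_1d_2d_3 \quad \text{and} \quad \gcd(n,d_2) = 1.
\end{equation}
The class $\beta$ may have any divisibility. The charges studied in \cite{CGMS} are equivalent to the type $(1,1,d)$ with $n=0$.

Let $\Stab^{\circ}(A)$ be the main component of the space of Bridgeland stability conditions \cite{BMS, OPT}. We call $\sigma \in \Stab^{\circ}(A)$ \emph{generic} if every $\sigma$-semistable object of class $v$ is stable.

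\subsection{Noncommutative deformations}
The category $\Perf(A)$ has a miniversal formal deformation over a smooth germ $T$ of dimension $15$, with tangent space
\[ \HH^2(A) = H^0(\wedge^2 T_A) \oplus H^1(T_A) \oplus H^2(\CO_A). \]
An admissible class $v$ stays of Hodge type on a smooth germ $T_v \subset T$ of dimension $9$. An arc $\gamma : \Spf \BC[[t]] \to T_v$ defines a formal deformation of $\Perf(A)$. Its \emph{generic fiber} is obtained by adjoining all roots of $t$ and inverting $t$.

Let $\Sigma_{\sigma}(\gamma)$ be the set of objects of the generic fiber, up to isomorphism and even shift, which have a model whose reduction is $\sigma$-semistable of class $v$. The group $G$ deforms along with the category, and its points over the field of Puiseux series act on $\Sigma_{\sigma}(\gamma)$. A statement holds for \emph{very general} arcs if it holds for all arcs not contained in any of countably many hypersurfaces of $T_v$.

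\begin{thm} \label{ThmRigid}
Let $v$ be admissible and let $\gamma$ be a very general arc in $T_v$.
\begin{enumerate}
\item[(a)] The set $\Sigma_{\sigma}(\gamma)$ does not depend on $\sigma \in \Stab^{\circ}(A)$.
\item[(b)] For every $E \in \Sigma_{\sigma}(\gamma)$ the groups $\Ext^i(E,E)$, $i = 0,1,2,3$, have dimensions $1,6,6,1$.
\item[(c)] The set $\Sigma_{\sigma}(\gamma)$ consists of exactly $\NN(\Delta(v))$ orbits.
\end{enumerate}
\end{thm}

So after deformation the moduli space modulo $G$ is a finite set of reduced points.

\subsection{Reduced DT cohomology}
We return to the undeformed threefold. Let $v$ be admissible and $\sigma$ generic. The group $G$ acts freely on the moduli space $M_{\sigma}(v)$, and
\[ K = M_{\sigma}(v)/G \]
is a proper algebraic space. It inherits an orientable d-critical structure from the moduli stack. For any orientation let $\phi_K$ be the perverse sheaf of vanishing cycles of \cite{BBDJS}. The Euler characteristic of $\phi_K$ is the reduced DT invariant.

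\begin{thm} \label{ThmVan}
Every component of $\Hom(H_1(K,\BZ),\BC^{\ast})$ contains a dense Zariski open set of rank one local systems $L$ such that
\[
\dim H^i(K, \phi_K \otimes L) =
\begin{cases}
\NN(\Delta(v)) & \text{if } i = 0, \\
0 & \text{if } i \neq 0.
\end{cases}
\]
\end{thm}

\begin{cor} \label{CorHilb}
If $(\beta,n)$ satisfies \eqref{curvecond}, then Theorem~\ref{ThmVan} holds for $K = \Hilb^n(A,\beta)/A$.
\end{cor}

For example, let $A$ be a general Jacobian, $\beta$ the class of the curve, and $n=1$. Then $K$ is singular with components of dimension $9$, and its twisted cohomology is $\BC^8$ in degree $0$. The theorem also restricts the ordinary geometry of the moduli spaces.

\begin{cor} \label{CorSmooth}
A non-singular connected component of $K$ with vanishing first Betti number is a point.
\end{cor}

Some hypothesis on $v$ is necessary. The class $1 - e^{-H}$ has negative discriminant, and its moduli space modulo $G$ has a component which is a finite quotient of the linear system $|H|$. Physics predicts the rigidity and the vanishing also without condition (iii). We do not prove this.

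\subsection{Relation to other work}
(1) The works \cite{Gul, BOPY, OS1, OS2, OPT, HP} concern the numerical invariants. The type $(0,0,d)$ is computed in \cite{OS1} and the type $(1,1,d)$ in \cite{BOPY, OS2}. Invariance under autoequivalences is proven in \cite{OPT}. The Euler characteristic in Corollary~\ref{CorHilb} agrees with the conjecture of \cite{BOPY}. We do not use any of these numerical results. Our subject is the rigidity and the vanishing, which Euler characteristics cannot detect.

\noindent (2) In the equivariant Hall algebras of \cite{OS1, OPT}, products of two reduced terms integrate to zero. Theorem~\ref{ThmRigid}(a) is a geometric counterpart: the walls themselves disappear after deformation. General formal deformations were used to remove unwanted objects on K3 surfaces in \cite{HMS}. The $9$-dimensional deformation of $(A,v)$ is central to Markman's work on Weil classes \cite{Ma}, where particular sheaves are shown to deform.

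\noindent (3) We simplify $v$ by alternating deformations and autoequivalences, as in \cite{Yo, HP}. Condition (iii) corresponds to projectivity in the sense of Bhargava \cite{Bh} and Krutelevich \cite{Kr}. The count on the theta divisor in Section~\ref{SecTheta} is the simplest case of the description of black holes by sheaves on divisors in \cite{MSW}.

\noindent (4) Theorem~\ref{ThmVan} is a generic vanishing theorem in the spirit of \cite{GL}. Its proof relies on Pridham's quantization of $(-1)$-shifted symplectic spaces \cite{Pr1, Pr2}.

\subsection{Plan of the paper}
Section~\ref{SecClasses} contains the linear algebra and arithmetic of admissible classes. In Section~\ref{SecNC} we construct the deformations and their moduli spaces. In Section~\ref{SecInv} we show that the statement of Theorem~\ref{ThmRigid} is preserved by wall-crossing, autoequivalences and polarized deformations. This reduces it to sheaves on a theta divisor, which we treat in Section~\ref{SecTheta}. In Section~\ref{SecVan} we prove Theorem~\ref{ThmVan} and the corollaries.

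\subsection{Conventions}
The ground field is $\BC$, and $\Lambda = \BC[[t]]$. A formal deformation over an $I$-adically complete ring $R$ is a compatible system of smooth proper dg categories over the rings $R/I^{n+1}$. An object is a compatible system of objects. Its class is the Chern character of its reduction.

\section{Admissible classes} \label{SecClasses}
\subsection{Overview}
We fix an admissible class $v$, and study its stabilizer and its orbit under autoequivalences. Note that $v$ is primitive by (iii). We will use the following known facts.
\begin{enumerate}
\item[(S1)] Every $\sigma \in \Stab^{\circ}(A)$ has the support property and is fixed by $G$. The semistable objects of class $v$ and given phase form an open substack of finite type of the stack of complexes. For generic $\sigma$ it is a $\BG_m$-gerbe over a proper algebraic space \cite{OPT, PiT, Po}.
\item[(S2)] All autoequivalences preserve $\Stab^{\circ}(A)$ \cite[Sec.3]{OPT}.
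\item[(S3)] If the leading term of $v$ is positive, there is a $\sigma \in \Stab^{\circ}(A)$ whose semistable objects of class $v$ are, up to even shift, the $H$-Gieseker semistable sheaves \cite[Sec.3]{OPT}.
\end{enumerate}
Since $v$ is primitive, the generic stability conditions are dense.

\subsection{The spin representation}
Write $V_{\BC} = \Fg \oplus \overline{\Fg}$, where $\Fg = H^0(T_A) \oplus H^1(\CO_A)$ is the Lie algebra of $G$. We have
\[ \HH^{\ast}(A) = \wedge^{\ast} \Fg, \qquad \HH_k(A) = \bigoplus_{p-q=k} H^{p,q}(A), \]
and the action of $\HH^{\ast}$ on $\HH_{\ast}$ is induced by that of $V$ \cite{CRV}.

Let $E$ have class $v$. The family $\{ gE \}$ on $G \times A$ is the pullback of $E$ under addition, tensored with the Poincar\'e bundle. Expanding its Chern character, and choosing signs suitably, we find that its slant products are
\begin{equation} \label{slant}
x \in H_1(G) \longmapsto x \cdot v, \qquad
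\xi \in H_2(G,\BR) \longmapsto \rho(\xi) v \mod \BR v.
\end{equation}
Here $\rho$ is the spin representation of $H_2(G,\BR) = \wedge^2 V_{\BR} \cong \mathfrak{so}(V_{\BR})$.

\begin{lemma} \label{LemFree}
Let $M$ be a $G$-invariant moduli space of simple objects of class $v$. Every orbit map induces a split injection $H_1(G,\BZ) \to H_1(M,\BZ)$, and $G$ acts freely.
\end{lemma}
\begin{proof}
A $\BG_m$-gerbe induces an isomorphism on $H_1$. So the universal complex defines a map $H_1(M,\BZ) \to K^1_{\mathrm{top}}(A) = H^{\mathrm{odd}}(A,\BZ)$. By \eqref{slant} and (iii) its restriction to $H_1(G,\BZ)$ is split injective. If $G'$ is the stabilizer of a point, then $H_1(G,\BZ) \to H_1(G/G',\BZ)$ is therefore split injective. This forces $G' = 0$.
\end{proof}

Let $\tau$ be a root of $(a^2-rb)\tau^2 + (rc-ab)\tau + (b^2-ac)$. It is not real by (ii), and
\[ v = u + \overline{u}, \qquad u \in \BC^{\ast} \cdot e^{\tau H}. \]
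Let $\Pi$ be the real plane spanned by the real and imaginary parts of $u$.

\begin{lemma} \label{LemSpin}
\textup{(a)} The map $\HH^2 \to \HH_{-2}$, $\theta \mapsto \theta \cdot v$, is surjective. Let $\Fp$ be its kernel. Every real even class annihilated by $\Fp$ lies in $\Pi$.

\textup{(b)} Let $\sigma \in \Stab^{\circ}(A)$ have central charge $Z$. If there is a $\sigma$-semistable object of class $v$, then $Z$ is injective on $\Pi$.
\end{lemma}
\begin{proof}
(a) The annihilator $W \subset V_{\BC}$ of $u$ is maximal isotropic, and $V_{\BC} = W \oplus \overline{W}$. We have $H^{\mathrm{ev}}(A,\BC) = \wedge^{\mathrm{ev}} \overline{W} \cdot u$, and $\overline{u}$ spans the top exterior power. Hence the stabilizer of $v$ in $\mathfrak{so}(V_{\BC})$ is $\Fs = \mathfrak{sl}(W)$, and the invariants of $\Fs$ are spanned by $u$ and $\overline{u}$.

The element $h \in \mathfrak{so}(V_{\BC})$ which acts on $\HH_k$ by $k$ lies in $\Fs$. Its eigenvalues on $W$ are $\pm 1$, so each occurs three times. The space $\Fp = \Fs \cap \wedge^2 \Fg$ is the $(-2)$-eigenspace of $\mathrm{ad}(h)$ in $\Fs$. So it has dimension $9 = \dim \HH^2 - \dim \HH_{-2}$, and together with $\overline{\Fp}$ it generates $\Fs$. Both claims follow.

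(b) Let $E$ be semistable and put $z(w) = -\mathrm{Im}(Z(w)/Z(v))$. We apply the positivity lemma of Bayer--Macr\`i \cite[Lem.3.3]{BM} to the family $\{gE\}$. By \eqref{slant}, it says that $\ell \cdot C = z(\rho([C])v)$ defines a nef class $\ell$ on $G$, and that $\ell \cdot C = 0$ only if the general objects along $C$ are S-equivalent. No non-zero object is fixed by all of $G$, so $\ell \neq 0$.

Let $e_H, f_H$ be the raising and lowering Lefschetz operators, and write $\tau = x+iy$. A positive multiple of $H^2 \in H_2(A)$ acts under $\rho$ as $f_H$. The positive curve class $H \in H^2(A) = H_2(\widehat{A})$ acts as $-e_H$. Moreover $\exp(x e_H)$ acts on $V_{\BR}$ by an invertible element of $\mathrm{End}(G) \otimes \BR$. So there is a positive definite real curve class $\xi$ on $G$ with
\[ \rho(\xi) = \exp(xe_H) \, (f_H - y^2 e_H) \, \exp(-xe_H). \]
Since $f_H e^{sH} = (3s - s^2H) e^{sH}$, we get
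\begin{equation} \label{rot} \rho(\xi) u = 3iy \, u. \end{equation}
Thus $\rho(\xi)v \in \Pi$. A non-zero semipositive Hermitian form pairs positively with $\xi$. Hence $z(\rho(\xi)v) = \ell \cdot \xi > 0$, while $z(v) = 0$.
\end{proof}

\subsection{Cubes}
Let $X = E_1 \times E_2 \times E_3$ be a product of elliptic curves, and let $h_i$ be the pullback of the point class of $E_i$. The autoequivalences of the factors induce the standard action of $\mathrm{SL}_2(\BZ)^3$ on
\[ \BZ[h_1,h_2,h_3] = \BZ^2 \otimes \BZ^2 \otimes \BZ^2. \]
They normalize the action of $V$, so they preserve condition (iii). Put
\[ v(d_1,d_2,d_3;n) = 1 - d_1h_2h_3 - d_2h_1h_3 - d_3h_1h_2 - n\, h_1h_2h_3. \]
For a principal polarization $\Theta$, and $\Delta = 4m+3\varepsilon$ with $\varepsilon \in \{0,1\}$, put
\begin{equation} \label{vtheta}
v_{\Delta} = \Theta + \varepsilon\, \Theta^2/2 - m\, \Theta^3/6.
\end{equation}
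This class has discriminant $\Delta$. On $X$ we take $\Theta = h_1+h_2+h_3$.

\begin{lemma} \label{LemCube}
\textup{(a)} Let $H = \sum_i e_i h_i$ be ample and let $v \in \BQ[H]$ be admissible. The $\mathrm{SL}_2(\BZ)^3$-orbit of $v$ contains a class $v(d_1,d_2,d_3;n)$ with the $d_i$ positive and pairwise coprime, and $4d_1d_2d_3 - n^2 = \Delta(v)$.

\textup{(b)} If $\Delta = 4d-n^2 > 0$, then $v(1,1,d;n)$ and $v_{\Delta}$ lie in the same orbit.
\end{lemma}
\begin{proof}
Slicing an element of $\BZ^2 \otimes \BZ^2 \otimes \BZ^2$ along the $i$-th factor gives two matrices $M_i, N_i$ and a binary form $Q_i = -\det(xM_i - yN_i)$. The three forms have the same discriminant. Bhargava proved that if they are primitive, then the proper equivalence classes of $Q_1$ and $Q_2$ determine the orbit \cite[Thm.1]{Bh}. For $v(d_1,d_2,d_3;n)$ we have
\[ Q_1 = (d_1,-n,d_2d_3), \quad Q_2 = (d_2,-n,d_1d_3), \quad Q_3 = (d_3,-n,d_1d_2). \]
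For this class, (iii) says that no prime divides $n$ and two of the $d_i$. Equivalently, the $Q_i$ are primitive.

(a) For $v \in \BQ[H]$ the three forms are obtained from $(a^2-rb,\, rc-ab,\, b^2-ac)$ by positive rescalings. Their discriminant is $-\Delta = -\Delta(v)$, so they are definite of the same sign. As $v$ is primitive, the Euclidean algorithm brings it to the form $v(d_1,d_2,d_3;n)$, see \cite[Appendix]{Bh}. The $d_i$ have the same sign and a positive product, so they are positive.

Choose positive integers $a_1, a_2$, prime to each other and to $2\Delta$, which are properly represented by $Q_1$ and $Q_2$. By the Chinese remainder theorem there is an $n'$ with
\[ Q_1 \sim (a_1,-n',a_2a_3), \quad Q_2 \sim (a_2,-n',a_1a_3), \quad 4a_1a_2a_3 = n'^2 + \Delta. \]
Adding $2ka_1a_2$ to $n'$ changes $a_3$ by $kn'$ modulo $a_1a_2$. Since $n'$ is prime to $a_1a_2$, we can make $a_3$ prime to $a_1a_2$. By Bhargava's theorem $v(a_1,a_2,a_3;n')$ is in the orbit of $v$.

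(b) All three forms of $v_{\Delta}$ equal $(1,-\varepsilon,\varepsilon+m)$. So for both classes the forms are primitive and $Q_1, Q_2$ are principal.
\end{proof}

\section{Noncommutative deformations} \label{SecNC}
\subsection{Overview}
We construct the miniversal deformation of $\Perf(A)$, allowing $A$ to vary over a curve. We then express Theorem~\ref{ThmRigid}(b,c) as a condition at one point of the base.

\subsection{Construction} \label{SubConstr}
Let $S$ be a point or a non-singular connected affine curve, and let $\CA \to S$ be a polarized family of abelian threefolds. After shrinking $S$ around any given point, the Hodge bundles are trivial, and $\CA$ is covered by the complements of finitely many symmetric relatively ample divisors flat over $S$. Let $R = \CO(S)[[\theta_1, \ldots, \theta_{15}]]$ and $R_n = R/(\theta)^{n+1}$.

\begin{lemma} \label{LemFamily}
There is a formal deformation $(\CC_n)$ of $\Perf(\CA)$ over $R$ whose Kodaira--Spencer map $\CO(S)^{15} \to \HH^2(\CA/S)$ is bijective, and to which $(-1)^{\ast}$ lifts as an $R$-linear involution.
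\end{lemma}
\begin{proof}
Let $\Fu = \bigoplus_{U \subset U'} \CO(U)$ be the diagram algebra of the cover, where $U, U'$ run over the intersections of its members. It is projective over $\CO(S)$. The category $\Perf(\CA)$ is a full subcategory of $\Perf(\Fu)$, and restriction identifies their Hochschild cohomologies \cite{LV}.

The involution $-1$ acts on $\Fu$, and it acts on $\HH^k$ by $(-1)^k$. So the invariant part of the Hochschild complex has second cohomology $\HH^2$ and no third cohomology. We obtain an equivariant flat deformation $\widehat{\Fu}$ of $\Fu$ over $R$ with bijective Kodaira--Spencer map.

Let $i^{\ast}$ and $i_{\ast}$ be extension and restriction of scalars along $\widehat{\Fu} \to \Fu$. Let $E$ be a symmetric generator of $\Perf(\CA)$. The Koszul complex of $\theta$ shows three things: $i_{\ast}E$ is perfect, $i^{\ast}i_{\ast}F$ is an iterated extension of shifts of $F$ for every $F$, and $i^{\ast}[-15]$ is right adjoint to $i_{\ast}$. Suppose $F \in D_{\mathrm{qc}}(\CA)$ satisfies $\Hom^{\ast}(i^{\ast}i_{\ast}E, F) = 0$. Then $\Hom^{\ast}(E, i^{\ast}i_{\ast}F) = 0$, so $i^{\ast}i_{\ast}F = 0$ and $F = 0$. Hence $i^{\ast}i_{\ast}E$ generates $\Perf(\CA)$.

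Let $\CC_n$ be the thick subcategory of $\Perf(\widehat{\Fu} \otimes_R R_n)$ generated by $i_{\ast}E \otimes^L_R R_n$. Its reduction is $\Perf(\CA)$. It is smooth and proper because perfectness can be checked modulo a nilpotent ideal.
\end{proof}

For $S$ a point we put $T = \Spf R$. The compactly generated deformations of $\Perf(A)$ form a subfunctor of a formal moduli problem with tangent space $\HH^2(A)$ \cite[Sec.5.3]{Lu}. Since $T$ is smooth with this tangent space, the family over $T$ is miniversal. It is therefore unique up to isomorphism and induces every formal deformation over a complete local base.

\subsection{Hodge loci}
Over $T$ the involution forces the Hochschild groups to be free and the Hodge spectral sequence to degenerate. Periodic cyclic homology is constant along nilpotent thickenings \cite{Go}. So a class $w \in \HH_0(A)$ has a horizontal extension. Let $T_w \subset T$ be the locus where this extension lies in negative cyclic homology. It is cut out by $6 = \dim \HH_{-2}$ equations, and has the following properties.
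\begin{enumerate}
\item[(H1)] The linear part of the equations is $\theta \mapsto \theta \cdot w$, up to sign. This is Getzler's formula for the Gauss--Manin connection \cite{Ge}.
\item[(H2)] If the deformation induced by $\Spf B \to T$ contains an object of class $w$, then the map factors through $T_w$. Indeed, the Chern character of the object is horizontal and lies in negative cyclic homology.
\end{enumerate}
By Lemma~\ref{LemSpin}(a), $T_v$ is smooth with tangent space $\Fp$, and for a real class $w$
\begin{equation} \label{generic}
T_v \subset T_w \ \Longrightarrow \ w \in \Pi.
\end{equation}

\subsection{Moduli spaces} \label{SubModuli}
Let $S$ be as in Section~\ref{SubConstr}. Let $M \to S$ be an open $G$-invariant subspace of the moduli space of simple objects of class $v$ without negative self-extensions. Assume $M$ is proper over $S$. By \cite{TV} the objects of $\CC_n$ with reduction in $M$ form a $\BG_m$-gerbe over an algebraic space $M_n$. It is a thickening of $M$, proper over $R_n$.

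In the same way the autoequivalences of $\CC_n$ with reduction in $G_0 = \CA \times_S \widehat{\CA}$ form a group space $G_n$. We show by induction that $G_n$ is smooth over $R_n$. The obstructions to extending the universal kernel to local smooth liftings of $G_{n-1}$ glue to a section of $\HH^2 \otimes (\theta)^n/(\theta)^{n+1}$ over $G_0$. This section is constant on the proper fibers of $G_0$ and vanishes at the identity. So it is zero.

By Lemma~\ref{LemFree} the group $G_n$ acts freely on $M_n$. Let $\widehat{M}$ and $\widehat{K}$ be the proper formal algebraic spaces over $R$ defined by $M_n$ and $M_n/G_n$.

An \emph{arc} is a continuous homomorphism $\gamma : R \to \Lambda$. A \emph{point over $\gamma$} is a lift of $\gamma$ with values in some $\BC[[t^{1/m}]]$. A point $E$ of $\widehat{M}$, or its image in $\widehat{K}$, is \emph{rigid} if $\Ext^1(E,E)$ has rank $6$. Equivalently, the pullback of $\Omega_{\widehat{K}/R}$ to this point is torsion.

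\begin{lemma} \label{LemArcs}
There are closed subsets $D' \subset D \subset \Spec R$ and an upper semicontinuous function $\nu : \Spec R \to \BZ$ such that, for every arc $\gamma$ with kernel $\Fq$,
\begin{enumerate}
\item[(a)] $\widehat{K}$ has a point over $\gamma$ if and only if $\Fq \in D$,
\item[(b)] $\widehat{K}$ has a non-rigid point over $\gamma$ if and only if $\Fq \in D'$,
\item[(c)] if $\Fq \notin D'$, then $\widehat{K}$ has exactly $\nu(\Fq)$ points over $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $P = R\Gamma(\widehat{K}, \CO)$ is perfect, since $\widehat{K}$ is proper and $R$ is regular. Let $D$ be its support and let $\nu(\Fq) = \dim H^0(P \otimes^L \kappa(\Fq))$. By base change, $P \otimes^L_R \Lambda$ is the hypercohomology of a bounded complex on the pullback $\widehat{K}_{\gamma}$. The cohomology sheaves of this complex are coherent, lie in degrees $\leq 0$, and equal $\CO$ in degree $0$.

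If there is no point over $\gamma$, then a power of $t$ annihilates $\CO_{\widehat{K}_{\gamma}}$, so $\Fq \notin D$. A point over $\gamma$ shows that the unit of $P \otimes^L \BC((t))$ is non-zero, so $\Fq \in D$. This proves (a). Part (b) is the same argument for the closed subspace defined by the zeroth Fitting ideal of $\Omega_{\widehat{K}/R}$.

If all points are rigid, then the generic fiber of each affine chart of $\widehat{K}_{\gamma}$ is finite \'etale. So $\widehat{K}_{\gamma}$ modulo $t$-torsion is finite over $\Lambda$, and the higher cohomology of every coherent sheaf is torsion. Hence $\nu(\Fq)$ is the rank of $H^0(\widehat{K}_{\gamma}, \CO)$, which is the number of points.
\end{proof}

Now let $S$ be a point and $M = M_{\sigma}(v)$ with $\sigma$ generic. An isomorphism between generic fibers can be rescaled to have non-zero reduction. So a model with stable reduction is unique. Hence the orbits in $\Sigma_{\sigma}(\gamma)$ are the points of $\widehat{K}$ over $\gamma$.

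\begin{defn}
The triple $(A,v,\sigma)$ is \emph{enumerative} if, over a very general arc in $T_v$, the space $\widehat{K}$ has exactly $\NN(\Delta(v))$ points and all of them are rigid.
\end{defn}

By Lemma~\ref{LemArcs} this means that the generic point of $T_v$ in $\Spec R$ is not in $D'$ and has $\nu = \NN(\Delta(v))$. An arc with very general tangent vector is very general. So it is enough to test such arcs.

\section{Invariance} \label{SecInv}
\subsection{Overview}
We show that being enumerative does not depend on $\sigma$, and is preserved by autoequivalences and by polarized deformations of $A$. The tool is a version of Langton's algorithm \cite{La}.

\subsection{Elementary modifications}
\begin{lemma} \label{LemLangton}
Every $\sigma_0 \in \Stab^{\circ}(A)$ has a neighborhood in which each $\sigma$ has the following property. Let $\CC$ be a formal deformation of $\Perf(A)$ over $\Lambda$, and let $E \in \CC$ have $\sigma_0$-semistable reduction of class $v$. Then one of the following holds.
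\begin{enumerate}
\item[(a)] After inverting $t$, the object $E$ is isomorphic to an object with $\sigma$-semistable reduction of class $v$.
\item[(b)] There is an object of $\CC$ whose class is not in $\BQ v$, and whose reduction is a direct summand of a $\sigma_0$-semistable object of class $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\CP$ be the abelian category of $\sigma_0$-semistable objects with the phase of the reduction $E_0$. Let $Z$ be the central charge of $\sigma$ and put $\vartheta(w) = \mathrm{Im}(Z(w)/Z(v))$. By the support property, the subobjects in $\CP$ of objects of class $v$ have only finitely many classes. Moreover, for $\sigma$ near $\sigma_0$, an object of class $v$ is $\sigma$-semistable if and only if it is $\sigma_0$-semistable and $\vartheta \leq 0$ on all these subobjects.

Assume $E_0$ is not $\sigma$-semistable. Let $\mu > 0$ be the maximum of $\vartheta$ on its subobjects. The subobjects attaining $\mu$ are closed under intersection. Let $B$ be the smallest one and let $F = E_0/B$. Then $\vartheta \leq 0$ on all subobjects of $F$.

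Let $i_{\ast}$ be the pushforward from the closed fiber, and let $E'$ be the fiber of $E \to i_{\ast}F$. It is isomorphic to $E$ after inverting $t$, and its reduction is an extension
\[ 0 \to F \to E'_0 \to B \to 0 \]
in $\CP$. Multiplication by $t$ on $E$ factors through a map $j : E \to E'$. The reduction of $j$ has kernel $B$ and image $F$.

We repeat the construction with $E'$, and obtain $\mu', B', F'$. The extension shows $\mu' \leq \mu$. If $\mu' = \mu$, then $B' \to B$ is surjective by the minimality of $B$. If the process stops we are in case (a).

Otherwise, since only finitely many classes occur, from some step on all maps $B' \to B$ are isomorphisms. So are then the maps $F \to E_0' \to F'$. Starting at this step, take the colimit of the maps $j$ in the ind-completion of each $\CC_n$. Colimits commute with base change, so we obtain a compatible system with reduction $F$. Its members are compact because $F$ is. Finally $B \oplus F$ is $\sigma_0$-semistable of class $v$, and $\vartheta(F) < 0$. So we are in case (b).
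\end{proof}

\subsection{Wall-crossing}
\begin{prop} \label{PropWall}
For a very general arc $\gamma$ in $T_v$, the set $\Sigma_{\sigma}(\gamma)$ does not depend on $\sigma \in \Stab^{\circ}(A)$.
\end{prop}
\begin{proof}
By \eqref{generic} we may assume that $\gamma$ lies in $T_w$ for no Chern character $w \notin \Pi$. Let $\sigma$ be close to $\sigma_0$. Then $\Sigma_{\sigma}(\gamma) \subset \Sigma_{\sigma_0}(\gamma)$. For the reverse inclusion we apply Lemma~\ref{LemLangton} over $\BC[[t^{1/m}]]$. In case (b) we obtain a class $w \notin \BQ v$ with $Z_0(w) \in \BR Z_0(v)$, where $Z_0$ is the central charge of $\sigma_0$. By (H2) we have $w \in \Pi$. This contradicts Lemma~\ref{LemSpin}(b). So $\Sigma_{\sigma}(\gamma)$ is locally constant on the connected space $\Stab^{\circ}(A)$.
\end{proof}

We may therefore say that the pair $(A,v)$ is enumerative.

\begin{cor} \label{CorAuto}
Let $\Phi$ be an autoequivalence such that $v$ and $\Phi v$ are admissible with the same discriminant. Then $(A,v)$ is enumerative if and only if $(A,\Phi v)$ is.
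\end{cor}
\begin{proof}
By miniversality $\Phi$ extends to the family over $T$, covering an automorphism of $T$. It identifies $T_v$ with $T_{\Phi v}$, and the formal moduli space of $(v,\sigma)$ with that of $(\Phi v, \Phi \sigma)$. Now use (S2).
\end{proof}

\subsection{Deformations}
\begin{prop} \label{PropDef}
Let $(A,H)$ and $(A',H')$ be polarized abelian threefolds of the same type. Let $f$ be a polynomial such that $v = f(H)$ is admissible. If $(A,f(H))$ is enumerative, then so is $(A',f(H'))$.
\end{prop}
\begin{proof}
The moduli space of polarized abelian threefolds of a given type is irreducible. So $A$ and $A'$ are fibers of a polarized family $\CA \to S$ over a non-singular connected curve, whose geometric generic fiber has Picard rank one. It suffices to compare fibers over an open set as in Section~\ref{SubConstr}. After a shift the leading term of $v$ is positive.

\vspace{2pt}\noindent
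\textbf{Step 1.} We construct a proper family of moduli spaces. Consider the relative stack of Gieseker semistable sheaves of class $v$. A class in $\BQ[H]$ is determined by its Hilbert polynomial, and $v$ is primitive. So the geometric generic fiber has no strictly semistable sheaves, and they occur over only finitely many $s \in S$.

For each such $s$ let $\sigma_0$ be as in (S3), choose a generic $\sigma$ close to it, and remove the closed set of $\sigma$-unstable objects from the fiber over $s$. What remains is a $\BG_m$-gerbe over an algebraic space $M \to S$. Each closed fiber of $M$ is the moduli space for a generic stability condition. The space $M$ is separated because stable limits are unique.

We check that limits exist along an arc in $S$. For a constant arc this is (S1). For a non-constant arc, take a Gieseker semistable limit and apply Lemma~\ref{LemLangton} if necessary. By Grothendieck's existence theorem the resulting objects are algebraic. In case (b) the class $w$ of the object is algebraic on the generic fiber, so $w \in \BQ[H]$. It is also the class of a summand of a Gieseker semistable sheaf of class $v$. Hence $w \in \BQ v$, a contradiction. So case (a) holds and $M$ is proper.

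\vspace{2pt}\noindent
\textbf{Step 2.} Let $D, D', \nu$ be attached to $M$ by Lemma~\ref{LemArcs}. For a closed point $s \in S$ let $\widehat{R}_s$ be the completed local ring of $R$ at $s$. The classifying map from $\Spf \widehat{R}_s$ to the miniversal base $T$ of $\CA_s$ is smooth. Let $Y_s \subset \Spec \widehat{R}_s$ be the preimage of $T_v$. It is regular of codimension $6$. Let $\eta_s \in \Spec R$ be the image of its generic point. We make three observations.
\begin{itemize}
\item $Y_s$ contains the curve $\theta = 0$. This follows from (H2), since a multiple of $v$ is the class of a complex on $\CA$.
\item The preimage of $D$ in $\Spec \widehat{R}_s$ lies in $Y_s$. This can be checked on arcs, where it follows from Lemma~\ref{LemArcs}(a) and (H2).
\item $(\CA_s,v)$ is enumerative if and only if $\eta_s \notin D'$ and $\nu(\eta_s) = \NN(\Delta(v))$. Indeed, a very general arc in $Y_s$ projects to a very general arc in $T_v$.
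\end{itemize}

Assume $(\CA_s,v)$ is enumerative. Since $\NN(\Delta(v)) > 0$, we have $\eta_s \in D$. So the preimage of $D$ is equal to $Y_s$. By flatness of completion, the closure $D_0$ of $\eta_s$ is then a component of $D$ of codimension $6$. It contains $S$ by the first observation. For any other $s' \in S$, the preimage of $D_0$ in $\Spec \widehat{R}_{s'}$ is thus non-empty of codimension $6$. It lies in $Y_{s'}$, so it equals $Y_{s'}$. Hence $\eta_{s'} = \eta_s$, and $(\CA_{s'},v)$ is enumerative.
\end{proof}

\section{Sheaves on the theta divisor} \label{SecTheta}
\subsection{Overview}
Let $(A,\Theta)$ be the Jacobian of a very general curve $C$ of genus $3$. Let $v = v_{\Delta}$ be the class \eqref{vtheta} with $\Delta > 0$. We prove the following, and then deduce Theorem~\ref{ThmRigid}.

\begin{prop} \label{PropTheta}
The pair $(A,v_{\Delta})$ is enumerative.
\end{prop}

\subsection{The moduli space}
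The divisor $i : \Theta \hookrightarrow A$ is the non-singular surface $\mathrm{Sym}^2 C$. We have $\Pic^0(\Theta) = \widehat{A}$ and $c_2(\Theta) = 6$. Its N\'eron--Severi group is freely generated by the restriction of $\Theta$ and the class $x$ of the curve $p + C$. Here $x^2 = 1$, $x \cdot \Theta = 3$ and $i_{\ast}x = \Theta^2/2$. The class $\lambda = x - \Theta/2$ satisfies $i_{\ast}\lambda = 0$ and $\lambda^2 = -1/2$.

Let $M$ be the Gieseker moduli space in class $v$. The Fitting support of a family of pure sheaves of class $v$ is a family of translates of $\Theta$. On it the sheaves are torsion free of rank one, hence stable. Up to translation they have the form $i_{\ast}(L \otimes I_Z)$. Let $k$ be the length of $Z$. By Riemann--Roch,
\[ \ch i_{\ast}(L \otimes I_Z) = i_{\ast}\big( e^{c_1(L) - \Theta/2} (1 + \Theta^2/24) \big) - k \, [\mathrm{pt}]. \]
This equals $v_{\Delta}$ if and only if
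\[ c_1(L) = j \lambda + \tfrac{1+\varepsilon}{2} \Theta \quad \text{and} \quad \Delta = 4k + j^2 - 1 \]
for some $j \in \BZ$. The second equation gives $j \equiv 1 + \varepsilon \bmod 2$, so this $c_1(L)$ is integral. Hence $M$ is non-singular, and
\begin{equation} \label{Mtheta}
M = \bigsqcup_{4k + j^2 - 1 = \Delta} G \times \Hilb^k(\Theta).
\end{equation}

\subsection{The first order obstruction}
A class $\theta \in \HH^2(A)$ induces an element $\theta_E \in \Ext^2(E,E)$. It is the obstruction to deforming $E$ to first order in the direction $\theta$ \cite{Lo}. By Serre duality these elements form a holomorphic $1$-form $\ob_{\theta}$ on $M$.

Let $\mathrm{sr} : \Ext^p(E,E) \to \HH_{-p}(A)$ be the semiregularity map \cite{BF}. It is $\HH^{\ast}$-linear. For $p=3$ it is the trace. For $p=1$ it is the K\"unneth component in $H^{1,0}(M) \otimes H^{\ast}(A)$ of the Chern character of the universal sheaf. So for a tangent vector $e$ we have, up to sign,
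\begin{equation} \label{obformula}
\ob_{\theta}(e) = \theta \cdot \mathrm{sr}(e) \ \in \HH_{-3}(A) \cong \BC.
\end{equation}
For $e \in \Fg$ this equals $e \cdot (\theta \cdot v)$ by \eqref{slant}. By Lemma~\ref{LemSpin}(a), the map
\begin{equation} \label{obG}
\HH^2(A) \to \Fg^{\vee}, \qquad \theta \mapsto \ob_{\theta}|_{\Fg},
\end{equation}
is therefore surjective with kernel $\Fp$. So for $\theta \in \Fp$ the form $\ob_{\theta}$ descends to $M/G$.

\begin{lemma} \label{LemZeros}
For general $\theta \in \Fp$ the form $\ob_{\theta}$ has exactly $\NN(\Delta)$ zeros on $M/G$, and all are non-degenerate.
\end{lemma}
\begin{proof}
Along $\Hilb^k(\Theta)$ the only contribution to $\mathrm{sr}(e)$ comes from the cycle class of the universal subscheme. It lies in $H^{2,3}(A) \cong T_0A$, and is up to sign the differential of the sum map $s : \Hilb^k(\Theta) \to A$. Write
\[ \theta = (\pi, \mu, B) \in H^0(\wedge^2 T_A) \oplus H^1(T_A) \oplus H^2(\CO_A). \]
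By \eqref{obformula} we have $\ob_{\theta} = s^{\ast}\alpha$, where $\alpha \in H^0(\Omega_A)$ is the contraction of $\pi$ with a volume form.

Every $\pi$ occurs for some $\theta \in \Fp$. Indeed, the $(0,2)$-part of $\theta \cdot v$ can be cancelled by the term $\mu \cdot \Theta$, since $\Theta$ is non-degenerate. The $(1,3)$-part can then be cancelled by $B \wedge \Theta$, by hard Lefschetz. So we may take $\alpha$ general. The invariant forms generate $\Omega_{\Theta}$, hence $\alpha|_{\Theta}$ has $c_2(\Theta) = 6$ zeros, all non-degenerate.

Near the support of a subscheme $Z \subset \Theta$, write $\alpha = dg$ and choose a holomorphic symplectic form. Near a zero of $\alpha$ we take coordinates with $g = z_1z_2$, and the form $dz_1 \wedge dz_2$. We have $s^{\ast}\alpha = d\tr(g | \CO_Z)$. The Hamiltonian flow of $\tr(g|\CO_Z)$ on the Hilbert scheme is induced by the flow of $g$. So the zeros of $s^{\ast}\alpha$ are the subschemes fixed by this flow.

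They are supported at the six zeros of $\alpha$, where the flow is the $\BC^{\ast}$-action with weights $(1,-1)$. The fixed subschemes are given by monomial ideals. The tangent weights are plus and minus the hook lengths, which are non-zero. So the zeros are non-degenerate and are indexed by $6$-tuples of partitions of total size $k$. Now compare \eqref{Mtheta} with \eqref{defN}.
\end{proof}

\subsection{Proof of Proposition~\ref{PropTheta}}
Let $\gamma$ be an arc in $T_v$ whose tangent vector $\theta_0 \in \Fp$ is as in Lemma~\ref{LemZeros}. Let $E \in M$, and let $p = \dim_E M$. This is also the dimension of $\Ext^1(E,E)$ and $\Ext^2(E,E)$. So the completion of $\widehat{M}$ at $E$ is cut out by $p$ equations $f(\theta,y)$ in $\BC[[\theta, y_1, \ldots, y_p]]$. They vanish for $\theta = 0$, because $M$ is non-singular. In a suitable frame of $\Omega_M$ their part of degree one in $\theta$ is $\ob_{\theta}(y)$. Substituting $\theta = t\theta'$ and dividing by $t$ gives
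\begin{equation} \label{blowup}
\ob_{\theta'}(y) + O(t) = 0 \quad \text{in } \BC[[t, \theta' - \theta_0, y]].
\end{equation}
In particular, every point over $\gamma$ reduces to a zero of $\ob_{\theta_0}$.

Let $E$ be such a zero, and let $Y$ be the germ defined by \eqref{blowup}. By Lemma~\ref{LemZeros} the derivative of \eqref{blowup} in $y$ has kernel $\Fg$ and cokernel $\Fg^{\vee}$. By \eqref{obG} the derivative in $\theta'$ maps onto this cokernel. So $Y$ is smooth over $\Lambda$, of total dimension $16$.

The same substitution in the equations of $T_v$ defines a smooth germ $Y'$ of dimension $10$, in the variables $(t,\theta')$. By (H2) and flatness over $\Lambda$, the projection maps $Y$ to $Y'$. The kernel of its differential is $\Fg$. So $Y \to Y'$ is smooth of relative dimension $6$.

The arc $\gamma$ is a section of $Y'$ over $\Lambda$. Hence there are points over $\gamma$ which reduce to $E$, they are rigid, and they form one orbit of the formal group of $G$. So the points of $\widehat{K}$ over $\gamma$ correspond bijectively to the zeros counted in Lemma~\ref{LemZeros}. \qed

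\subsection{Proof of Theorem~\ref{ThmRigid}}
Part (a) is Proposition~\ref{PropWall}. For (b) and (c) we show that every admissible pair $(A,v)$ is enumerative. The dimensions in (b) then follow from semicontinuity and $\chi(E,E) = 0$, together with Serre duality in the deformed category (see Section~\ref{SubRed}).

We change $(A,v)$ in five steps, using Proposition~\ref{PropDef} and Corollary~\ref{CorAuto}.
\begin{enumerate}
\item Deform $(A,H)$ to a product $X$ of elliptic curves with a product polarization.
\item By Lemma~\ref{LemCube}(a), replace $v$ by $v(d_1,d_2,d_3;n)$ with the $d_i$ positive and pairwise coprime.
\item Let $d = d_1d_2d_3$ and $H' = \sum_i (d/d_i) h_i$. Then $H'$ has type $(1,d,d)$ and
\[ v(d_1,d_2,d_3;n) = 1 - \frac{H'^2}{2d} - \frac{n H'^3}{6d^2}. \]
The same is true for the triple $(1,1,d)$. So we can deform to $(X, v(1,1,d;n))$.
\item By Lemma~\ref{LemCube}(b), replace this class by $v_{\Delta}$.
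\item Deform $(X,\Theta)$ to a very general Jacobian.
\end{enumerate}
All these classes are admissible with the same discriminant. The last pair is enumerative by Proposition~\ref{PropTheta}. \qed

\section{Vanishing cycles} \label{SecVan}
\subsection{Overview}
Let $v$ be admissible and $\sigma$ generic. Write $M = M_{\sigma}(v)$, $K = M/G$ and $N = \NN(\Delta(v))$. Fix a very general arc in $T_v$. By Theorem~\ref{ThmRigid}, $K$ is the closed fiber of a formal space $\widehat{K}$ over $\Lambda$ whose generic fiber is finite \'etale of degree $N$. We first lift $\widehat{K}$ to a $(-1)$-shifted symplectic derived space. We then quantize it, and show that deforming $K$ has the same effect on $\phi_K$ as twisting by a local system.

All spaces in this section are compatible systems over the rings $\Lambda/t^{n+1}$. Their cohomology is that of the homotopy limit over $n$. We write $G$ also for the deformed group. After extracting a root of $t$ we may assume that $\widehat{M}$ has a $\Lambda$-point $F$.

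\subsection{Symplectic reduction} \label{SubRed}
The degree $3$ negative cyclic homology of the deformed category equals $\HH_3$, which is free of rank one. A generator is a Calabi--Yau structure. It is preserved by $G$, since $G$ is proper and connected. It induces a $(-1)$-shifted symplectic form $\omega$ on the derived moduli stack $\bM$ of objects with reduction in $M$. The underlying $2$-form is the Serre pairing \cite{PTVV, BD}.

Let $\CM$ be the truncation of the closed fiber of $\bM$. Its d-critical structure is a section of the coherent sheaf $\mathcal{H}^{-1}(\BL_{\CM})$. Since $G$ is proper, this section is invariant and descends to $K$.

\begin{prop} \label{PropRed}
There is a $(-1)$-shifted symplectic derived algebraic space $\bK$ over $\Lambda$ with truncation $\widehat{K}$. Its closed fiber induces the above d-critical structure on $K$, and is orientable.
\end{prop}
\begin{proof}
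Let $\bM' = \bM/B\BG_m$ and $\bY = \bM'/G$. The derived algebraic space $\bY$ has truncation $\widehat{K}$. Its tangent complex at a closed point $E$ has cohomology
\[ \Ext^1(E,E)/\Fg, \quad \Ext^2(E,E), \quad \Ext^3(E,E) \]
in degrees $0,1,2$. We will replace the second group by $\Fg^{\perp}$ and the third by $0$. We do so by imposing equations of negative degree, which do not change the truncation. Step 2 is a case of symplectic rigidification, compare \cite{PY}.

\vspace{2pt}\noindent
\textbf{Step 1.} Since $\chi(v,v) = 0$, the line bundle $\det R\Hom(gF,E)$ descends to $G \times \bM'$. By \eqref{slant} its first Chern class on $G$ is $\xi \mapsto \pm\chi(\rho(\xi)v,v)$. This alternating form on $W \oplus \overline{W}$ is $\mathfrak{sl}(W)$-invariant, and it is non-zero by \eqref{rot}. So it is non-degenerate.

We obtain a $G$-equivariant map from $\bM'$ to a component $\mathbf{Pic}$ of the rigidified derived Picard stack of $G$. The truncation of $\mathbf{Pic}$ is $G/\Gamma$ for a finite group $\Gamma$. Hence $\bP = \mathbf{Pic}/G$ has truncation $B\Gamma$, and coherent sheaves on $\bP$ have no higher cohomology. This has two consequences.

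First, the $G$-torsor $\mathbf{Pic} \to \bP$ reduces to $\Gamma$. Indeed, the reduction over the closed point extends through all thickenings because $G/\Gamma$ is smooth. Pulling back along $\bY \to \bP$ gives a $\Gamma$-torsor $\widetilde{\bY} \to \bY$ and a $\Gamma$-equivariant map $\widetilde{\bY} \to \bM'$ over $\bY$.

Second, $H^{-1}(\bP,\CO) = H^2(G,\CO_G)^{\vee}$. These functions pull back to $\bY$. At $E$ their differentials are the components of the derivative $\Ext^2(E,E) \to H^2(G,\CO_G)$ of the determinant map. The semiregularity map commutes with Fourier--Mukai transforms, so this derivative factors as
\[ \Ext^2(E,E) \xrightarrow{\ \mathrm{sr}\ } \HH_{-2}(A) \longrightarrow H^2(G,\CO_G). \]
The first map is the transpose of the inclusion $\Fg \to \Ext^1(E,E)$. By \eqref{slant} the second is the transpose of $\wedge^2 \overline{\Fg} \to \HH_2(A)$, $\xi \mapsto \rho(\xi) v$. So it is injective by Lemma~\ref{LemSpin}(a). We can therefore choose six of the functions whose differentials at every point are independent with common kernel $\Fg^{\perp}$. Let $\bY_1$ be their derived zero locus, and let $\widetilde{\bY}_1$ be its $\Gamma$-cover.

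\vspace{2pt}\noindent
\textbf{Step 2.} Pull back the gerbe $\bM \to \bM'$ to a gerbe $\CG \to \widetilde{\bY}_1$. The form $\omega$ gives a class in $H^1(F^2\DR(\CG))$, where $\DR$ is the Hodge completed derived de Rham complex over $\Lambda$. The de Rham cohomology of $B\BG_m$ is a polynomial ring on a class of type $(1,1)$. So the cone of $F^2\DR(\widetilde{\bY}_1) \to F^2\DR(\CG)$ has a filtration with graded pieces
\[ F^{2-i}\DR(\widetilde{\bY}_1)[-2i], \qquad i \geq 1. \]
The full complex $\DR$ computes singular cohomology \cite{Bt}, so it has no cohomology in negative degrees. Hence the only obstruction to descending $\omega$ is a class
\[ \mu \in H^{-1}(F^1\DR(\widetilde{\bY}_1)) = H^{-2}(\widetilde{\bY}_1, \CO). \]
Its differential is the contraction of $\omega$ with $\mathrm{id}_E$, which is the trace on $\Ext^3(E,E)$. The class $\mu$ is $\Gamma$-invariant because the Calabi--Yau structure is. So it descends to $\bY_1$.

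Let $\bK$ be the derived zero locus of $\mu$. The form $\omega$ descends to the $\Gamma$-cover of $\bK$, and its average over $\Gamma$ is a closed $2$-form on $\bK$. At $E$ it is the Serre pairing between $\Ext^1(E,E)/\Fg$ and $\Fg^{\perp}$, which is perfect. On the $\Gamma$-cover the induced d-critical structure is the pullback of that of $\CM$, as required.

\vspace{2pt}\noindent
\textbf{Step 3.} The obstruction to an orientation lies in $H^2(K,\BZ/2)$. Its pullback to $M$ vanishes, since the virtual canonical bundle of $\CM$ has a square root \cite{JU}, necessarily of weight $0$. By Lemma~\ref{LemFree} and the Leray--Hirsch theorem the pullback is injective.
\end{proof}

Fix an orientation of $K$. It extends uniquely through nilpotent and derived thickenings, and gives a square root $\CL$ of the dualizing line bundle of $\bK$. We write $\bK_n, \CL_n$ for the terms over $\Lambda/t^{n+1}$.

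\subsection{Quantization}
We use the following results of Pridham \cite{Pr1, Pr2}. We work in the analytic topology of $K$, for which see \cite{Pr3}.
\begin{enumerate}
\item[(Q1)] On a $(-1)$-shifted symplectic derived Deligne--Mumford stack over a $\BC$-algebra, a square root $\CL$ of the dualizing bundle has a canonical quantization, compatible with base change. It is a sheaf of complexes given on local cofibrant models by
\[ Q = \Big( \CL[[\hbar]], \ \ \delta + \sum_{p \geq 2} \hbar^{p-1} \delta_p \Big). \]
Here $\delta$ is the differential of $\CL$, and $\delta_p$ is a differential operator of order at most $p$. The symbols of the $\delta_p$ form the Poisson structure.
\item[(Q2)] Over $\BC$, the localization $Q[\hbar^{-1}]$ is the perverse sheaf of vanishing cycles of \cite{BBDJS}, with coefficients extended to $\BC((\hbar))$.
\end{enumerate}
On the critical locus of a function $f$, the complex $Q$ is a shift of the twisted de Rham complex $(\Omega^{\bullet}[[\hbar]], df + \hbar d)$. Let $Q_n$ be the quantization of $\CL_n$.

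\begin{lemma} \label{LemTwist}
There is a local system $L_t$ on $K$ of free rank one $\BC((\hbar))[[t]]$-modules, trivial modulo $t$, such that for all $n$
\[ Q_n[\hbar^{-1}] \simeq Q_0[\hbar^{-1}] \otimes_{\BC((\hbar))} L_t/t^{n+1}. \]
\end{lemma}

For a deformation $f + tg$ of a function, the isomorphism is multiplication by $e^{tg/\hbar}$. The local system records that $g$ exists only locally.

\begin{proof}
Let $\mathcal{D}_p$ be the differential operators of order at most $p$ on $\CL_0$. Following \cite[Sec.1.1]{Pr1}, consider the sheaf of dg algebras
\[ \CZ = \prod_{p \geq 0} \hbar^p \mathcal{D}_p, \]
whose differential is the commutator with the differential of $Q_0$. It is $\hbar$-adically complete and acts on $Q_0$. The quotient $\CZ/\hbar\CZ$ is the completed complex of polyvector fields with the Poisson differential. By non-degeneracy it is quasi-isomorphic to the completed derived de Rham complex of $\bK_0$. By the Poincar\'e lemma the latter resolves the constant sheaf $\BC$. So the unit $\BC[[\hbar]] \to \CZ$ is a quasi-isomorphism, and so is
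\begin{equation} \label{centre}
\BC((\hbar)) \to \CZ[\hbar^{-1}].
\end{equation}

Consider the sheaf of dg Lie subalgebras
\[ \Fh = \prod_{p \geq 1} \hbar^{p-1} \mathcal{D}_p \ \subset\ \CZ[\hbar^{-1}]. \]
Its quotient $\mathcal{D}_1$ is the Atiyah algebra of $\CL_0$, which governs the deformations of the pair $(\bK_0,\CL_0)$. The factors with $p \geq 2$ govern quantizations, by the definition in \cite{Pr1}. Explicitly, a local cofibrant model of $(\bK_n, \CL_n, Q_n)$ is obtained from one for $n=0$ by extending scalars and adding a Maurer--Cartan element of $\Fh \otimes (t)/(t^{n+1})$ to the differential. Equivalences between such models are gauge equivalences.

By descent \cite{Hi}, the system $(\bK_n,\CL_n,Q_n)$ is given by a Maurer--Cartan element of $R\Gamma(K,\Fh) \,\widehat{\otimes}\, t\Lambda$. The complexes $Q_n$ are the deformations of $Q_0$ which this element induces through the action of $\Fh$. The action on $Q_0[\hbar^{-1}]$ factors through $\CZ[\hbar^{-1}]$. By \eqref{centre}, the image of our element is gauge equivalent to one coming from the abelian dg Lie algebra $R\Gamma(K,\BC((\hbar)))$. The latter is a class in $H^1(K,\BC((\hbar))) \,\widehat{\otimes}\, t\Lambda$, and its exponential defines $L_t$.
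\end{proof}

\subsection{Proof of Theorem~\ref{ThmVan}}
Let $L$ be any rank one local system on $K$, and put
\[ P = \operatorname{holim}_n R\Gamma(K, Q_n \otimes L). \]
This complex of $\BC[[t,\hbar]]$-modules is derived complete. Its reduction modulo $(t,\hbar)$ is $R\Gamma(\bK_0, \CL_0 \otimes L)$. The reduction has finite total dimension, since $\bK_0$ is proper and quasi-smooth. So $P$ is perfect. We compute the generic ranks of its cohomology in two ways.

First, $P/\hbar = R\Gamma(\bK, \CL \otimes L)$. Locally $\CO_{\bK}$ is the Koszul complex of $p$ functions on a smooth formal $\Lambda$-scheme of relative dimension $p$. By Theorem~\ref{ThmRigid} the generic fiber of their zero locus is \'etale. So the cohomology sheaves of $\CO_{\bK}$ in non-zero degrees are $t$-torsion. In degree $0$, modulo torsion, we get a finite flat $\Lambda$-algebra of rank $N$. Hence $(P/\hbar)[t^{-1}]$ is a vector space of dimension $N$ in degree $0$. By Nakayama's lemma, the localization of $P$ at the prime $(\hbar)$ is a free module of rank $N$ in degree $0$.

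Second, by Lemma~\ref{LemTwist}, (Q2) and the compactness of $K$, the perfect complexes of $\BC((\hbar))[[t]]$-modules
\[ P \otimes^L \BC((\hbar))[[t]] \quad \text{and} \quad R\Gamma(K, \phi_K \otimes L \otimes L_t) \]
are isomorphic modulo $t^{n+1}$ for every $n$. So their cohomology groups have the same ranks. Thus, after inverting $t$, the second complex has cohomology only in degree $0$, of dimension $N$.

Twisting $\phi_K$ by the universal local system and taking cohomology gives a perfect complex on the algebraic group $\Hom(H_1(K,\BZ),\BC^{\ast})$, compatible with base change. The locus where it is a vector bundle of rank $N$ in degree $0$ is Zariski open. We have shown that this locus contains the field valued point $L \otimes L_t$, which specializes to $L$. So it is dense in the component of $L$. \qed

\subsection{Proof of the corollaries}
The Gieseker moduli space in class $(1,0,-\beta,-n)$ is $\Hilb^n(A,\beta) \times \widehat{A}$, and all its points are stable. So Corollary~\ref{CorHilb} follows from (S3).

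Let $Y \subset K$ be a non-singular connected component. Then $\phi_K|_Y$ is a rank one local system placed in degree $-\dim Y$. If $b_1(Y) = 0$, there is a component of $\Hom(H_1(K,\BZ),\BC^{\ast})$ on all of which $(\phi_K \otimes L)|_Y$ is constant. For these $L$ the cohomology in degree $-\dim Y$ is non-zero. By Theorem~\ref{ThmVan} we get $\dim Y = 0$, which is Corollary~\ref{CorSmooth}. \qed

\begin{thebibliography}{99}

\bibitem{BM} A.~Bayer and E.~Macr\`i, {\em Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. {\bf 27} (2014).

\bibitem{BMS} A.~Bayer, E.~Macr\`i, and P.~Stellari, {\em The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. {\bf 206} (2016).

\bibitem{Bh} M.~Bhargava, {\em Higher composition laws I}, Ann. of Math. (2) {\bf 159} (2004).

\bibitem{Bt} B.~Bhatt, {\em Completions and derived de Rham cohomology}, arXiv:1207.6193.

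\bibitem{BBDJS} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce, and B.~Szendr\H{o}i, {\em Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. {\bf 11} (2015).

\bibitem{BD} C.~Brav and T.~Dyckerhoff, {\em Relative Calabi--Yau structures II}, Selecta Math. {\bf 27} (2021).

\bibitem{BOPY} J.~Bryan, G.~Oberdieck, R.~Pandharipande, and Q.~Yin, {\em Curve counting on abelian surfaces and threefolds}, Algebr. Geom. {\bf 5} (2018).

\bibitem{BF} R.-O.~Buchweitz and H.~Flenner, {\em A semiregularity map for modules and applications to deformations}, Compositio Math. {\bf 137} (2003).

\bibitem{CRV} D.~Calaque, C.~Rossi, and M.~Van den Bergh, {\em C\u{a}ld\u{a}raru's conjecture and Tsygan's formality}, Ann. of Math. (2) {\bf 176} (2012).

\bibitem{CGMS} A.~Chowdhury, R.~Garavuso, S.~Mondal, and A.~Sen, {\em Do all BPS black hole microstates carry zero angular momentum?}, JHEP 04 (2016), 082.

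\bibitem{CM} A.~Chowdhury and S.~Maji, {\em Pure D-brane black holes: BPS counting and non-BPS vacua}, arXiv:2601.07927.

\bibitem{Ge} E.~Getzler, {\em Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology}, Israel Math. Conf. Proc. {\bf 7} (1993).

\bibitem{Go} T.~Goodwillie, {\em Cyclic homology, derivations, and the free loopspace}, Topology {\bf 24} (1985).

\bibitem{GL} M.~Green and R.~Lazarsfeld, {\em Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. {\bf 90} (1987).

\bibitem{Gul} M.~Gulbrandsen, {\em Donaldson--Thomas invariants for complexes on abelian threefolds}, Math. Z. {\bf 273} (2013).

\bibitem{Hi} V.~Hinich, {\em Descent of Deligne groupoids}, Int. Math. Res. Not. (1997), and {\em Deformations of sheaves of algebras}, Adv. Math. {\bf 195} (2005).

\bibitem{HP} J.~Hotchkiss and A.~Perry, {\em The period-index conjecture for abelian threefolds and Donaldson--Thomas theory}, arXiv:2405.03315.

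\bibitem{HMS} D.~Huybrechts, E.~Macr\`i, and P.~Stellari, {\em Derived equivalences of K3 surfaces and orientation}, Duke Math. J. {\bf 149} (2009).

\bibitem{JU} D.~Joyce and M.~Upmeier, {\em Orientation data for moduli spaces of coherent sheaves over Calabi--Yau 3-folds}, Adv. Math. {\bf 381} (2021).

\bibitem{Kr} S.~Krutelevich, {\em Jordan algebras, exceptional groups, and Bhargava composition}, J. Algebra {\bf 314} (2007).

\bibitem{La} S.~Langton, {\em Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. (2) {\bf 101} (1975).

\bibitem{Lo} W.~Lowen, {\em Hochschild cohomology, the characteristic morphism and derived deformations}, Compositio Math. {\bf 144} (2008).

\bibitem{LV} W.~Lowen and M.~Van den Bergh, {\em Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. {\bf 198} (2005).

\bibitem{Lu} J.~Lurie, {\em Derived algebraic geometry X: formal moduli problems}, 2011.

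\bibitem{MMS} J.~Maldacena, G.~Moore, and A.~Strominger, {\em Counting BPS black holes in toroidal type II string theory}, arXiv:hep-th/9903163.

\bibitem{MSW} J.~Maldacena, A.~Strominger, and E.~Witten, {\em Black hole entropy in M-theory}, JHEP 12 (1997), 002.

\bibitem{Ma} E.~Markman, {\em Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.

\bibitem{OPT} G.~Oberdieck, D.~Piyaratne, and Y.~Toda, {\em Donaldson--Thomas invariants of abelian threefolds and Bridgeland stability conditions}, J. Algebraic Geom. {\bf 31} (2022).

\bibitem{OS1} G.~Oberdieck and J.~Shen, {\em Reduced Donaldson--Thomas invariants and the ring of dual numbers}, arXiv:1612.03102.

\bibitem{OS2} G.~Oberdieck and J.~Shen, {\em Curve counting on elliptic Calabi--Yau threefolds via derived categories}, J. Eur. Math. Soc. {\bf 22} (2020).

\bibitem{PTVV} T.~Pantev, B.~To\"en, M.~Vaqui\'e, and G.~Vezzosi, {\em Shifted symplectic structures}, Publ. Math. IH\'ES {\bf 117} (2013).

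\bibitem{PY} H.~Park and J.~You, {\em Shifted symplectic rigidification}, arXiv:2604.04008.

\bibitem{PiT} D.~Piyaratne and Y.~Toda, {\em Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. {\bf 747} (2019).

\bibitem{Po} A.~Polishchuk, {\em Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. {\bf 7} (2007).

\bibitem{Pr1} J.~P.~Pridham, {\em Deformation quantisation for $(-1)$-shifted symplectic structures and vanishing cycles}, Algebr. Geom. {\bf 6} (2019).

\bibitem{Pr3} J.~P.~Pridham, {\em A differential graded model for derived analytic geometry}, Adv. Math. {\bf 360} (2020).

\bibitem{Pr2} J.~P.~Pridham, {\em Deformation quantisation of exact shifted symplectic structures, with an application to vanishing cycles}, arXiv:2511.07602.

\bibitem{Sen} A.~Sen, {\em Arithmetic of quantum entropy function}, JHEP 08 (2009), 068.

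\bibitem{TV} B.~To\"en and M.~Vaqui\'e, {\em Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 40} (2007).

\bibitem{Yo} K.~Yoshioka, {\em Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. {\bf 321} (2001).

\end{thebibliography}
\end{document}
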